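\documentclass{amsproc}
\usepackage{amsmath,amssymb,mathrsfs}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\RN}{\mathrm{N}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\SF}{\mathscr{F}}
\newcommand{\SB}{\mathscr{B}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
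\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The spectral large sieve over number fields]{The spectral large sieve for Maass forms over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field of degree $d$ with $r$ archimedean places. We show that the spherical Hecke--Maass cusp forms over $F$ with spectral parameters of size $T$ satisfy the optimal large sieve inequality at length $N=T^{\nu}$ exactly when $\nu\leqslant 2r$ or $\nu\geqslant 2d$. Thus it holds at all lengths if and only if $F$ is totally real. Just beyond $N=T^{2r}$ the large sieve constant grows like $N^{1/[F:E]}$, where $E$ is the maximal totally real subfield of $F$. If $[F:E]\leqslant2$, we find its order for all $N$. We also extend the inequalities of Deshouillers--Iwaniec and Jutila for cusp forms to every number field.
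\end{abstract}

\maketitle

\section{Introduction}

The spectral large sieve of Deshouillers and Iwaniec \cite{DI} says that the Hecke eigenvalues of cusp forms over $\BQ$ are as close to orthogonal as the number of forms and the length of the sum permit. Jutila \cite{Ju} proved that this persists in short spectral windows, and Hu, Petrow and Young \cite{HPY} treated families with prescribed local components. These inequalities are basic tools in the study of moments and zeros of $L$-functions.

In this paper we decide, for every number field, at which lengths the spherical Hecke--Maass forms have this property. The answer depends on the signature of the field, and the extent of the failure depends on its totally real subfields.

\subsection{The large sieve problem}

Let $\pi$ be a cuspidal automorphic representation of $\PGL_2$ over a number field $F$, with $L(s,\pi)=\sum\lambda_\pi(\fn)\RN(\fn)^{-s}$. Its harmonic weight $\omega_\pi$ is given by
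\[
\omega_\pi^{-1}=\mathop{\mathrm{Res}}_{s=1}\sum_{\fn}|\lambda_\pi(\fn)|^2\,\RN(\fn)^{-s}.
\]

\begin{defn}[Large sieve constants]
For a set $\SF$ of such representations, let $\CL(\SF,N)$ be the least constant such that
\[
\sum_{\pi\in\SF}\omega_\pi\bigg|\sum_{\RN(\fn)\leqslant N}a_\fn\lambda_\pi(\fn)\bigg|^2\leqslant \CL(\SF,N)\sum_\fn|a_\fn|^2
\]
for all complex $a_\fn$. Define $\CL^\flat(\SF,N)$ likewise with the range $N<\RN(\fn)\leqslant 2N$.
\end{defn}

The constant $\CL(\SF,N)$ increases with $N$, and by duality
\begin{equation}\label{eq:dyadic}
\CL(\SF,N)\leqslant\sum_{j\geqslant1}\CL^\flat(\SF,N/2^j).
\end{equation}
The large sieve is called optimal if $\CL(\SF,N)$ is essentially bounded by $|\SF|+N$. This can fail, as it does for $\Gamma_1(q)$ \cite{IL} and for cubic and quartic characters \cite{DR,FDH}.

Consider the Maass forms for $\PGL_2(\BZ[i])$ with spectral parameter up to $T$, about $T^3$ in number. Watt \cite{Wa} obtained the constant $T^3+T^{3/2}N^{1+\eps}$. Qi \cite{Qi} improved it to $\min(T^{3+\eps}+TN^{1+\eps},\,T^4+N^{1+\eps})$ and recorded $T^3+N^{1+\eps}$ as the conjectural bound. Over a general number field there are inequalities for arbitrary families \cite{TZ,PT}, obtained from Rankin--Selberg $L$-functions by the method of \cite{DK}. These are optimal only for $N$ much larger than the family.

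\subsection*{Setup}

Fix $F$ of degree $d$, with $r_1$ real and $r_2$ complex places, and put $r=r_1+r_2$. Let $E$ be the maximal totally real subfield of $F$, and let
\[
\kappa=[F:E].
\]
For $v\mid\infty$ let $d_v=[F_v:\BR]$, and for a tuple $R=(R_v)_{v\mid\infty}$ write $\RN(R)=\prod R_v^{d_v}$.

The Casimir eigenvalue of $\pi_v$ is $\Lambda_v(\pi)=\frac14+t_v^2\in F_v$. For real $v$, we have $t_v=t$ if $\pi_v$ is induced from $|x|^{it}$ or $\mathrm{sgn}(x)|x|^{it}$, and $t_v=i(k-1)/2$ if $\pi_v$ is the discrete series of weight $k$. For complex $v$, we have $t_v=t-ip/2$ if $\pi_v$ is induced from $|z|^{2it}(z/|z|)^p$.

Let $\SB(T)$ be the set of $\pi$ that are spherical at every place and satisfy $T\leqslant t_v\leqslant 2T$ for all $v\mid\infty$. Its size is about $T^{d+r}$. We abbreviate $\CL(T,N)=\CL(\SB(T),N)$, and write $A\approx B$ if $T^{-\eps}B\ll A\ll T^\eps B$ for every $\eps>0$.

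\subsection{Main results}

\subsubsection{The large sieve in spectral discs}

We begin with families cut out by a disc in each $F_v$. Let $\iota(\fq)=\RN(\fq)\prod_{\fp\mid\fq}(1+1/\RN(\fp))$.

\begin{thm}\label{thm:disc}
For $v\mid\infty$ let $\Lambda^0_v\in F_v$ and $R_v\geqslant 1+|\Lambda_v^0|^{1/2}$. Let $\SF$ be the set of $\pi$ of conductor dividing $\fq$ such that $|\Lambda_v(\pi)-\Lambda^0_v|\leqslant R_v$ for all $v\mid\infty$. Then, for $N\geqslant\frac12$,
\[
\CL^\flat(\SF,N)\ll_F\iota(\fq)\bigg(\RN(R)+\frac{N}{\RN(\fq)}\bigg).
\]
\end{thm}

The choice $R_v\asymp T_v\Delta_v$ corresponds to a window of radius $\Delta_v\geqslant1$ at height $T_v\geqslant\Delta_v$. For $F=\BQ$ one recovers the cuspidal bounds of \cite{DI,Ju} for newforms, without the factor $N^\eps$.

\subsubsection{The large sieve for spherical forms}

At a complex place the spherical spectrum fills a segment, not a disc. The next theorem locates the length at which orthogonality breaks down and gives the exact rate at which it does so.

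\begin{thm}\label{thm:threshold}
For every number field $F$ and $1\leqslant N\leqslant T^{2r+1/(4d)}$, we have
\[
\CL(T,N)\approx T^{d+r}\bigg(1+\frac{N}{T^{2r}}\bigg)^{1/\kappa}.
\]
\end{thm}

For example, over a complex cubic field $\CL(T,N)\approx T^5+T^{11/3}N^{1/3}$ for $N\leqslant T^{49/12}$. For general $N$ we have the following result.

\begin{thm}\label{thm:global}
For every number field $F$ and $N\geqslant1$, we have
\begin{equation}\label{eq:upper}
\CL(T,N)\ll T^{d+r}\log T+T^dN^{1/2}+N.
\end{equation}
If $\kappa\geqslant2$ and $T^{2r}\leqslant N\leqslant T^{2d}$, then
\begin{equation}\label{eq:lower}
\CL(T,N)\gg T^{-\eps}N\,(T^{2d}/N)^{1/\kappa}.
\end{equation}
If $\kappa\leqslant2$, in particular if $F$ is totally real or CM, then for all $N\geqslant 1$
\begin{equation}\label{eq:exact}
\CL(T,N)\approx T^{d+r}+T^dN^{1/2}+N.
\end{equation}
\end{thm}

Together these answer the question of optimality.

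\begin{cor}\label{cor:main}
Fix $\nu\geqslant0$ and let $N=T^\nu$. The inequality
\[
\CL(T,N)\ll T^\eps\big(T^{d+r}+N\big)
\]
holds for all $\eps>0$ if and only if $\nu\leqslant 2r$ or $\nu\geqslant 2d$. It therefore holds for every $\nu$ if and only if $F$ is totally real.
\end{cor}

\begin{rem}
The conjectural bound in {\rm\cite{Qi}} thus fails, as does its analogue over every field with a complex place. When $\kappa\geqslant3$ and $T^{2r+1/(4d)}<N<T^{2d}$, we do not determine the exact order of $\CL(T,N)$.
\end{rem}

For the upper bounds we apply Parseval's identity on a horosphere to a linear combination of cusp forms, as is classically done for a single form \cite[\S3.2]{Iw}. All the forms are given the same compactly supported Kirillov function. Such vectors were used by Venkatesh \cite{Ve}, and ours are approximate eigenvectors in the manner of \cite{NV,JN}. This reduces the problem to counting points of $\mathbb P^1(F)$, which we do by Gallagher's larger sieve \cite{Ga}. For the spherical family the points have their cross-ratios in $E$, and this produces the exponent $1/\kappa$. The device of enlarging the spherical family, used for \eqref{eq:upper}, appears in \cite{Qi}.

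For the lower bounds we apply Vorono\"i summation to a sum over a sector of angle $1/T$ that contains unusually many integers. The Hankel transform of such a sector does not oscillate with the spectral parameter. A related narrow sector and lack of oscillation were observed for the complex Bessel integral by Liu and Qi \cite[\S3.2]{LQ}.

\subsection*{Notation}

The parameter $T$ is sufficiently large. Implied constants may depend on $F$, on $\eps$ and on other quantities declared fixed, and $\eps$ may change from line to line. Negligible means $O_A(T^{-A})$ for all $A$. We write $|\cdot|$ for the usual absolute value, $|\cdot|_v$ for the normalized one on $F_v$, and $|\cdot|_\BA$ for the idelic modulus.

\section{Preliminaries}

Let $\CO$, $\fd$ and $\BA$ be the integers, different and adeles of $F$, and let $F_\infty=F\otimes\BR$. Let $\psi$ be the character of $\BA/F$ with $\psi_\infty(x)=e^{2\pi i\Tr(x)}$. Let $G=\PGL_2$, let $P$ be its upper triangular subgroup, and put
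\[
\bn(x)=\begin{pmatrix}1&x\\&1\end{pmatrix},\quad
\ba(y)=\begin{pmatrix}y&\\&1\end{pmatrix},\quad
\bn^-(X)=\begin{pmatrix}1&\\X&1\end{pmatrix},\quad
\mathbf w=\begin{pmatrix}&1\\-1&\end{pmatrix}.
\]
The Hecke congruence subgroup $K_0(\fq)$ has index $\iota(\fq)$ in $G(\widehat\CO)$.

\subsection{Cusp forms and the Kirillov model}

We use the following standard facts; see \cite{JL} and \cite[\S\S2.2, 3.1]{MV}. The smooth vectors of $\pi_\infty$ are realized as functions $V$ on $F_\infty^\times$, with
\[
\pi_\infty(\bn(x)\ba(u))V(y)=\psi_\infty(xy)V(uy).
\]
This space contains $C_c^\infty(F_\infty^\times)$, and $\|V\|^2=\int|V(y)|^2d^\times y$ is an invariant norm. Suppose that the conductor of $\pi$ divides $\fq$. Taking the newvector at the finite places gives a $G(F_\infty)$-equivariant map $V\mapsto\varphi_{\pi,V}$ to right $K_0(\fq)$-invariant cusp forms, with
\begin{equation}\label{eq:fourier}
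\varphi_{\pi,V}(\bn(x)\ba(y))=\sum_{n\in F^\times}\frac{\lambda_\pi(ny\fd)}{\sqrt{\RN(ny\fd)}}V(ny_\infty)\psi(nx),\qquad x\in\BA,\ y\in\BA^\times.
\end{equation}
Here $\lambda_\pi$ vanishes on non-integral ideals. By the Rankin--Selberg method \cite[Lemma 2.2.3]{MV}, the norm in $L^2(G(F)\backslash G(\BA))$ satisfies
\begin{equation}\label{eq:norm}
\|\varphi_{\pi,V}\|^2=c_F\,\omega_\pi^{-1}\|V\|^2.
\end{equation}

\begin{lem}\label{lem:lie}
Let $v\mid\infty$ and $\Lambda=\Lambda_v(\pi)$. Put $\CD=y\,\partial_y^2+\Lambda/y$ and, for complex $v$, $\overline\CD=\bar y\,\partial_{\bar y}^2+\bar\Lambda/\bar y$. For $X\in F_v$, the derivative of $\pi_v(\bn^-(sX))$ at $s=0$ is
\[
\frac{i}{2\pi}X\CD\quad(v\text{ real}),\qquad \frac{i}{2\pi}\big(X\CD+\bar X\overline\CD\big)\quad(v\text{ complex}).
\]
\end{lem}

\begin{proof}
Let $\mathsf e,\mathsf h,\mathsf f$ be the usual basis of $\mathfrak{sl}_2$. Then $\mathsf e$ acts by $2\pi iy$, $\mathsf h/2$ acts by $y\partial_y$, and the Casimir element $\mathsf h^2/4-\mathsf h/2+\mathsf{ef}$ acts by $-\Lambda$. Solve for $\mathsf f$. For complex $v$, do this in both copies of $\mathfrak{sl}_2$ in the complexified Lie algebra, whose Casimir elements act by $-\Lambda$ and $-\bar\Lambda$.
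\end{proof}

\subsection{The Vorono\"i formula}

Let $\pi\in\SB(T)$, $t=(t_v)$, and $V=\prod V_v\in C_c^\infty(F_\infty^\times)$. Put $\widetilde V_t=\pi_\infty(\mathbf w)V$. Since $\mathbf w$ lies in $G(F)$ and its finite part lies in $G(\widehat\CO)$, \eqref{eq:fourier} gives
\begin{equation}\label{eq:voronoi}
\sum_{0\neq m\in\fd^{-1}}\frac{\lambda_\pi(m\fd)}{\sqrt{\RN(m\fd)}}V(m)=\sum_{0\neq n\in\fd^{-1}}\frac{\lambda_\pi(n\fd)}{\sqrt{\RN(n\fd)}}\widetilde V_t(n).
\end{equation}
Let $\chi_{s,\ell}(y)=|y|_v^s(y/|y|)^\ell$, where $\ell\in\{0,1\}$ for real $v$ and $\ell\in\BZ$ for complex $v$. Let $\breve V_v(s,\ell)=\int V_v\,\chi_{s,\ell}\,d^\times y$. By the local functional equation \cite{JL}, $\widetilde V_t$ is the product of the functions
\begin{equation}\label{eq:mellin}
\widetilde V_{t,v}(y)=c_v\sum_\ell\int_{\Re s=\sigma}\gamma_{t_v}(s,\ell)\,\breve V_v(s,\ell)\,\chi_{s,\ell}(y)\,ds,\qquad\sigma<\tfrac12,
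\end{equation}
where $c_v$ is a constant and
\begin{equation}\label{eq:gamma}
\gamma_{t}(s,\ell)=(-1)^\ell(d_v\pi)^{2d_vs}\prod_\pm\frac{\Gamma(z_\pm-d_vs/2)}{\Gamma(z_\pm+d_vs/2)},\qquad z_\pm=\frac{d_v}4+\frac{|\ell|}2\pm\frac{id_vt}2.
\end{equation}
These formulas define $\widetilde V_t$ for all $t\in[T,2T]^r$.

\subsection{Sobolev's inequality}

Applying the fundamental theorem of calculus in each variable gives
\begin{equation}\label{eq:sobolev}
\sup_{[0,1]^k}|\Phi|^2\ll_k\sum_{\alpha\in\{0,1\}^k}\int_{[0,1]^k}|\partial^\alpha\Phi|^2 .
\end{equation}

\begin{lem}\label{lem:angular}
Let $Y\geqslant T$, and let $c_\ell$ be supported on a cube of side $T$ in $\BZ^{r_2}$. Then
\[
\sum_{\substack{n\in\fd^{-1}\\0<|n_v|\leqslant Y}}\bigg|\sum_\ell c_\ell\prod_{v\ \mathrm{complex}}\Big(\frac{n_v}{|n_v|}\Big)^{\ell_v}\bigg|^2\ll Y^d\sum_\ell|c_\ell|^2.
\]
\end{lem}

\begin{proof}
We may translate the cube so that it contains $0$. Divide the torus of arguments into cubes of side $\asymp1/T$. The $n$ belonging to one of them lie in a box with $r$ sides $O(Y)$ and $r_2$ sides $O(Y/T)$, so there are $O(Y^dT^{-r_2})$ of them. By \eqref{eq:sobolev} and Parseval, the squared suprema of the trigonometric polynomial on these cubes have sum $O(T^{r_2}\sum|c_\ell|^2)$.
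\end{proof}

\subsection{Orthogonality for short sums}

The next lemma is a form of the Kuznetsov formula with no Kloosterman terms. It is needed only for lower bounds, so its proof may use Theorem \ref{thm:disc}.

\begin{lem}\label{lem:short}
Fix $\eta>0$. Let $b_\fm$ be supported on $O(T^{d-1})$ integral ideals, each of norm $O(T^{d-\eta})$. Then
\[
\sum_{\pi\in\SB(T)}\omega_\pi\bigg|\sum_\fm b_\fm\lambda_\pi(\fm)\bigg|^2\gg T^{d+r-\eps}\sum_\fm|b_\fm|^2.
\]
\end{lem}

\begin{proof}
Assume that $\sum|b_\fm|^2=1$. Fix a real even Schwartz function $f$ with $f(0)=1$ and compactly supported Fourier transform. Put $\Delta=T^{1-\eps}$ and
\[
h(t)=\prod_{v\mid\infty}\bigg(f\Big(\frac{t_v-3T/2}{\Delta}\Big)+f\Big(\frac{t_v+3T/2}\Delta\Big)\bigg)^2 .
\]
This is non-negative on the spherical unitary dual. By the Paley--Wiener theorem it is the spherical transform of a smooth bi-invariant function $k_\infty$ supported in a fixed compact set. Let $k=k_\infty\otimes1_{G(\widehat\CO)}$ and $K(g,g')=\sum_{\gamma\in G(F)}k(g^{-1}\gamma g')$.

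Let $V_t^\circ$ be the spherical Kirillov function of norm one. It is proportional to $\prod|y_v|_v^{1/2}K_{id_vt_v}(2\pi d_v|y_v|)$. We have
\[
\int_0^\infty K_{it}(y)^2y^{s-1}dy=2^{s-3}\,\Gamma(s/2)^2\,|\Gamma(s/2+it)|^2/\Gamma(s),\qquad s>0.
\]
Hence, for $t\in[T,2T]^r$, the means of $|y_v|^2$ and $|y_v|^4$ against $|V_t^\circ|^2d^\times y$ are $\asymp T^2$ and $\asymp T^4$. By Cauchy--Schwarz there is a constant $c>0$ such that
\[
w(t)=\int_{\min_v|y_v|\geqslant cT}|V_t^\circ(y)|^2d^\times y
\]
satisfies $w(t)\gg1$ on $[T,2T]^r$. Also $w(t)\leqslant1$ for all $t$.

Let $\fm,\fm'$ be in the support of $b$. Take ideles $y,y'$ with $y\fd=\fm$, $y'\fd=\fm'$, $y_\infty=y'_\infty$, and $|y_v|\geqslant cT$ for all $v\mid\infty$. Then $|y|_\BA,|y'|_\BA\gg T^\eta$. Consider
\[
\iint_{(\BA/F)^2}K(\bn(x)\ba(y),\bn(x')\ba(y'))\,\psi(x'-x)\,dx\,dx'.
\]
The Iwasawa height satisfies $\mathrm{ht}(\gamma g)\,\mathrm{ht}(g)\leqslant1$ for $\gamma\notin P(F)$, so only $\gamma\in P(F)$ contribute. After unfolding the $x$-integral, the $x'$-integral removes all but the unipotent $\gamma$. What remains is
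\[
\int_\BA k\big(\ba(y)^{-1}\bn(x)\ba(y')\big)\psi(x)\,dx=c'\,\frac{\delta_{\fm,\fm'}}{\RN(\fm)}\int_{\BR^r}h(t)|V^\circ_t(y_\infty)|^2d\mu(t),
\]
by Kontorovich--Lebedev inversion. Here $c'>0$, and $d\mu$ is the product of $t_v\tanh(\pi t_v)dt_v$ over real $v$ and $t_v^2dt_v$ over complex $v$.

Now insert the spectral expansion of $K$ \cite{GJ} and use \eqref{eq:fourier} and \eqref{eq:norm}. Multiply by $b_\fm\bar b_{\fm'}\sqrt{\RN(\fm\fm')}$, sum over $\fm,\fm'$, and integrate over $y_\infty$. With constants $c_1,c_2>0$, this gives
\begin{equation}\label{eq:kuz}
\sum_\pi\omega_\pi(hw)(t_\pi)|B_\pi|^2+c_1\int\frac{(hw)(t_\chi)|B_\chi|^2}{|L(1,\chi^2)|^2}d\chi=c_2\int hw\,d\mu.
\end{equation}
Here $\pi$ runs over the everywhere spherical cuspidal representations, and $\chi$ runs over the unitary Hecke characters unramified at all places. We have written $B_\pi=\sum b_\fm\lambda_\pi(\fm)$ and $B_\chi=\sum b_\fm\sum_{\mathfrak a\fb=\fm}\chi(\mathfrak a\fb^{-1})$.

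The right side of \eqref{eq:kuz} is $\gg T^d\Delta^r$. The characters with all $|t_{\chi,v}|\leqslant U$, where $U\geqslant1$, have measure $O(U^r)$, and the classical zero-free region gives $1/L(1,\chi^2)\ll U^\eps$ for them. Since $|B_\chi|^2\ll T^{d-1+\eps}$, the Eisenstein term is $O(T^{d+r-1+\eps})$. Finally, the $\pi\notin\SB(T)$ contribute negligibly, by the rapid decay of $h$ and the polynomial bound in Theorem \ref{thm:disc}.
\end{proof}

\section{Analysis in the Kirillov model}

By a \emph{box} we mean a set $B=\{\sum x_je_j:0\leqslant x_j\leqslant1\}$, where $e_1,\dots,e_d$ is a real basis of $F_\infty$.

\begin{defn}\label{def:adapted}
A box $B$ is adapted to $\SF$ if there are a unitary character $\xi$ of $F_\infty$ and a smooth function $V\neq0$, supported in $\{|y_v-1|\leqslant\frac12\text{ for all }v\}$, such that
\[
V_{\pi,\alpha}=\partial_x^\alpha\Big(\xi(X)\,\pi_\infty(\bn^-(X))V\Big)\Big|_{X=0},\qquad X=\sum x_je_j,
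\]
satisfies $\|V_{\pi,\alpha}\|\ll_F\|V\|$ for all $\pi\in\SF$ and $\alpha\in\{0,1\}^d$.
\end{defn}

Note that $V$ may not depend on $\pi$. In the next two lemmas $V$ and $\xi$ are products over the archimedean places, and $u\neq0$ is a fixed function in $C_c^\infty(-\frac14,\frac14)$.

\subsection{The case of a disc}

\begin{lem}\label{lem:disc}
Let $\SF$ be as in Theorem {\rm\ref{thm:disc}}. The box with edge $1/R_v$ at each real $v$, and edges $1/R_v$, $i/R_v$ at each complex $v$, is adapted to $\SF$.
\end{lem}

\begin{proof}
Fix $v$ and drop it from the notation. Let $\mu=4(1+|\Lambda^0|)$ and $\xi(X)=\exp(i\mu\Tr(X)/2\pi)$. By Lemma \ref{lem:lie}, the derivatives along the edges are bounded linear combinations of $(\CD+\mu)/R$ and, if $v$ is complex, $(\overline\CD+\mu)/R$.

On the complex disc $|y-1|\leqslant\frac23$ we have $\Re(\Lambda^0+\mu y)>0$. Define there the holomorphic function
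\[
S(y)=\int_1^y\sqrt{\Lambda^0+\mu z}\,\frac{dz}z .
\]
On $|y-1|\leqslant\frac12$, each derivative of $S$ is $O(\sqrt\mu)=O(R)$. For real $v$ put $\Sigma=S$ and $V=e^{i\Sigma}u(y-1)$. For complex $v$ put $\Sigma=S+\bar S$ and $V=e^{i\Sigma}u(\Re y-1)u(\Im y)$. In both cases $\Sigma$ is real on the support of $V$. Since $yS'^2=\Lambda^0/y+\mu$, we have
\[
e^{-i\Sigma}(\CD+\mu)e^{i\Sigma}=y\,\partial_y^2+2iyS'\partial_y+iyS''+\frac{\Lambda-\Lambda^0}{y}.
\]
For $\overline\CD+\mu$ the same holds with $y,S,\Lambda,\Lambda^0$ replaced by their conjugates. The coefficients on the right and their derivatives are $O(R)$, which proves the lemma.
\end{proof}

\subsection{The case of a segment}

\begin{lem}\label{lem:segment}
Let $B_T$ be the box with edge $T^{-2}$ at each real $v$, and edges $T^{-2}$, $iT^{-1}$ at each complex $v$. Then $B_T$ is adapted to $\SB(T)$, and $\mathrm{vol}(B_T)\asymp T^{-d-r}$.
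\end{lem}

\begin{proof}
Take $\xi=1$. Here $\Lambda=\Lambda_v(\pi)$ is real and $O(T^2)$, so $V=u(y-1)$ works for real $v$. For complex $v$ write $y=a+ib$ and take $V=u(a-1)u(Tb)$. Since $\Lambda$ is real,
\begin{align*}
\CD+\overline\CD&=\tfrac12a(\partial_a^2-\partial_b^2)+b\,\partial_a\partial_b+2\Lambda a/|y|^2,\\
i(\CD-\overline\CD)&=-\tfrac12b(\partial_a^2-\partial_b^2)+a\,\partial_a\partial_b+2\Lambda b/|y|^2.
\end{align*}
In the coordinates $(a,Tb)$, the coefficients of $T^{-2}(\CD+\overline\CD)$ and $iT^{-1}(\CD-\overline\CD)$ are bounded on the support of $V$, as are their derivatives. Now apply Lemma \ref{lem:lie}.
\end{proof}

\subsection{The Hankel transform of a narrow sector}\label{sec:sector}

Fix $C\geqslant2$. Let $1\leqslant M\leqslant T$, and choose an angle $\theta_v$ for each complex $v$. Consider the sector
\begin{equation}\label{eq:sector}
M/C\leqslant|y_v|\leqslant CM\quad(v\mid\infty),\qquad|\arg y_v-\theta_v|\leqslant C/T\quad(v\text{ complex}).
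\end{equation}
Fix non-negative $u_0\in C_c^\infty(0,\infty)$ and $u_1\in C_c^\infty(\BR)$, equal to $1$ on $[1/C,C]$ and $[-C,C]$ respectively. Let
\[
V(y)=\prod_{v\mid\infty}u_0(|y_v|/M)\prod_{v\ \mathrm{complex}}u_1\big(T\arg(y_ve^{-i\theta_v})\big),\qquad Y=T^2/M,
\]
where the last argument is taken in $(-\pi,\pi]$.

\begin{lem}\label{lem:hankel}
For $t\in[T,2T]^r$, we have $\widetilde V_t(y)\ll_A\prod_v(1+|y_v|/Y)^{-A}$. Moreover, for $\alpha\in\{0,1\}^r$,
\begin{equation}\label{eq:hankel}
\sum_{\substack{n\in\fd^{-1}\\0<|n_v|\leqslant YT^\eps}}\frac{\big|T^{|\alpha|}\partial_t^\alpha\widetilde V_t(n)\big|^2}{\RN(n\fd)}\ll T^{-r_2+O(\eps)}.
\end{equation}
\end{lem}

\begin{proof}
Write $s=\sigma+i\tau$ with $\sigma<\frac12$ fixed. Partial integration gives
\[
\breve V_v(s,\ell)\ll_A M^{d_v\sigma}\,T^{1-d_v}(1+|\tau|)^{-A}(1+|\ell|/T)^{-A}.
\]
In \eqref{eq:gamma}, pair each numerator with the denominator of the opposite sign. Their arguments have opposite imaginary parts, so Stirling's formula gives
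\[
\gamma_{t_v}(s,\ell)\ll\prod_\pm(1+|\ell|+|t_v\pm\tau|)^{-d_v\sigma}.
\]
The first assertion follows from \eqref{eq:mellin} with $\sigma=0$ and $\sigma=-A$.

Now let $\sigma=\frac12-\eps$. Then $\gamma_{t_v}(s,\ell)\ll T^{-2d_v\sigma}(1+|\tau|)^2$. With $\Psi=\Gamma'/\Gamma$, we have
\[
\partial_{t_v}\log\gamma_{t_v}(s,\ell)=\frac{id_v}2\sum_\pm\pm\big(\Psi(z_\pm-d_vs/2)-\Psi(z_\pm+d_vs/2)\big).
\]
On the segment joining the two arguments $\Psi'$ is bounded, and it is $O(1/T)$ if $|\tau|\leqslant T/2$. So this logarithmic derivative is $O((1+|\tau|)^2/T)$, uniformly in $\ell$. It follows that $T^{|\alpha|}\partial_t^\alpha\widetilde V_t(n)$ is an integral over $\tau\in\BR^r$ and a sum over $\ell$ of $\prod_v\chi_{s_v,\ell_v}(n_v)$, with coefficients
\[
\ll_A Y^{-d\sigma}\,T^{-r_2}\prod_v(1+|\tau_v|)^{-A}(1+|\ell_v|/T)^{-A}.
\]
Divide the $\ell$ at the complex places into cubes of side $T$. Apply Minkowski's inequality in $\tau$, in the cubes, and in the $\ell_v$ at real places. Then use Lemma \ref{lem:angular} and $\RN(n\fd)^{2\sigma-1}\leqslant1$. The sum in \eqref{eq:hankel} is
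\[
\ll Y^{-2d\sigma}\,T^{-2r_2}\cdot(YT^\eps)^d\,T^{r_2}\ll T^{-r_2+O(\eps)}.\qedhere
\]
\end{proof}

\section{Counting cusps}

Fix a large constant $C_0=C_0(F)$. For a box $B$, let $\Omega$ be the set of all $\bn(x)\ba(y)\bn^-(X)k$ with
\[
x\in\BA,\quad y\in\BA^\times,\quad 1/C_0\leqslant N|y|_\BA\leqslant C_0,\quad X\in B,\quad k\in K_0(\fq).
\]
It is left invariant under $P(F)$. Define
\[
J(B,N)=\sup_{g\in G(\BA)}\#\{\gamma\in P(F)\backslash G(F):\gamma g\in\Omega\}.
\]

\subsection{Reduction to a count}

\begin{prop}\label{prop:reduction}
Suppose that $B$ is adapted to $\SF$ and that the conductors in $\SF$ divide $\fq$. Then
\[
\CL^\flat(\SF,N)\ll\iota(\fq)\,J(B,N)/\mathrm{vol}(B).
\]
\end{prop}

\begin{proof}
We may assume that $\SF$ is finite. Let $b(\fn)=\sum_\pi c_\pi\lambda_\pi(\fn)$, where $\sum|c_\pi|^2/\omega_\pi=1$. By duality it suffices to bound $\sum_{N<\RN(\fn)\leqslant2N}|b(\fn)|^2$. In the notation of Definition \ref{def:adapted}, put
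\[
\varphi=\sum_\pi c_\pi\varphi_{\pi,V},\qquad\varphi_\alpha=\sum_\pi c_\pi\varphi_{\pi,V_{\pi,\alpha}}.
\]
Distinct $\pi$ are orthogonal, so $\|\varphi_\alpha\|\ll\|V\|$ by \eqref{eq:norm}.

Let $\int dp$ denote integration over $p=\bn(x)\ba(y)$ against $dx\,d^\times y/|y|_\BA$, where $x\in\BA/F$, $y\in\BA^\times/F^\times$ and $1/C_0\leqslant N|y|_\BA\leqslant C_0$. Apply Parseval's identity in $x$ to \eqref{eq:fourier}, and unfold the $y$-integral to $\BA^\times$. If $y\fd=\fn$ and $V(y_\infty)\neq0$, then $|y|_\BA\asymp1/\RN(\fn)$. Hence
\[
\|V\|^2\sum_{N<\RN(\fn)\leqslant2N}|b(\fn)|^2\ll\int|\varphi(p)|^2dp .
\]
By \eqref{eq:sobolev} for the function $X\mapsto\xi(X)\varphi(p\,\bn^-(X))$, the right side is
\[
\ll\frac1{\mathrm{vol}(B)}\sum_\alpha\int_B\int|\varphi_\alpha(p\,\bn^-(X))|^2dp\,dX.
\]
The measure $dp_\infty\,dX$ is Haar measure on the open cell of $G(F_\infty)$. Also, $K_0(\fq)$ contains $P(\widehat\CO)$ and has volume $\asymp1/\iota(\fq)$. So the double integral is
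\[
\asymp\iota(\fq)\int_{P(F)\backslash\Omega}|\varphi_\alpha(g)|^2dg\leqslant\iota(\fq)\,J(B,N)\,\|\varphi_\alpha\|^2.\qedhere
\]
\end{proof}

\subsection{Estimates for $J(B,N)$}

Suppose that $|X_v-X'_v|\leqslant\rho_v$ for all $X,X'\in B$ and $v\mid\infty$, and put
\[
Z=N\,\RN(\rho)/\RN(\fq).
\]
Fix $g$, and let $\gamma_1,\dots,\gamma_J$ be distinct elements of $P(F)\backslash G(F)$ with $\gamma_ig\in\Omega$. Lift them and $g$ to $\GL_2$. Let $y_i$ and $X_i$ be coordinates of $\gamma_ig$ in $\Omega$. The bottom row of $\gamma_ig$ can be written as $\beta_iu_i$, where:
\begin{itemize}
\item $\beta_i\in\BA^\times$ and $|\beta_i|_\BA^2\,|y_i|_\BA=|\det g|_\BA$;
\item $u_{i,\infty}=(X_i,1)$;
\item $u_{i,\fp}$ is a primitive vector in $\CO_\fp^2$ with first entry in $\fq\CO_\fp$.
\end{itemize}
For $i\neq j$ let $\delta_{ij}=\det(u_i,u_j)$. The bottom rows of $\gamma_i$ and $\gamma_j$ are not proportional, so $\beta_i\beta_j\delta_{ij}\in F^\times\det g$. Therefore, for distinct indices,
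\begin{equation}\label{eq:delta}
|\delta_{ij}|_\BA\asymp\frac1N,\qquad\varrho_{ijkl}=\frac{\delta_{ij}\delta_{kl}}{\delta_{ik}\delta_{jl}}\in F^\times.
\end{equation}
Since $\delta_{ij,\infty}=X_i-X_j$, the integral ideal $\fb_{ij}=\delta_{ij}\fq^{-1}$ has norm $O(Z)$.

\begin{lem}\label{lem:gallagher}
We have $J\ll1+Z$. If $\fq=(1)$ and all the cross-ratios $\varrho_{ijkl}$ lie in $E$, then $J\ll1+Z^{1/\kappa}$.
\end{lem}

\begin{proof}
Assume that $J\geqslant2$. For $\fp\nmid\fq$, sort the indices by the class of $u_{i,\fp}$ in $\mathbb P^1(\CO/\fp)$. For $\fp\mid\fq$, sort them by the class in $\fq/\fp\fq$ of the ratio of the two entries of $u_{i,\fp}$. Let $\nu_\fp\leqslant\RN(\fp)+1$ be the number of classes that occur. If $i\neq j$ are in the same class, then $\fp\mid\fb_{ij}$. By Cauchy--Schwarz there are at least $J^2/\nu_\fp-J$ such ordered pairs. Thus, for any finite set $\mathcal P$ of primes,
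\begin{equation}\label{eq:larger}
\sum_{\fp\in\mathcal P}\Big(\frac{J^2}{\nu_\fp}-J\Big)\log\RN(\fp)\leqslant\sum_{i\neq j}\log\RN(\fb_{ij})\leqslant J^2(\log Z+O(1)).
\end{equation}
Take the primes of norm at most $J$. By the estimates of Mertens and Chebyshev, the left side is at least $J^2(\log J-O(1))$. This proves the first assertion.

For the second, let $\fp$ lie over the prime $p$ of $E$, whose residue field has $q_p$ elements. We claim that $\nu_\fp\leqslant q_p+1$. We may suppose that $u_1,u_2,u_3$ lie in distinct classes. If $u_l$ lies in a further class, then $\varrho_{123l}$ is a $\fp$-adic unit, and it reduces to the cross-ratio of the four classes. This residue determines the class of $u_l$. It differs from $0$ and $1$, and it lies in the residue field of $p$. Hence $\nu_\fp\leqslant3+(q_p-2)$, as claimed.

Now let $\mathcal P$ consist of the primes above those $p$ that are unramified in $F$ and have $q_p\leqslant J$. Since $\sum_{\fp\mid p}\log\RN(\fp)=\kappa\log q_p$, the left side of \eqref{eq:larger} is at least $\kappa J^2(\log J-O(1))$.
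\end{proof}

\begin{lem}\label{lem:real}
Let $\fq=(1)$ and $N\leqslant T^{2r+1/(4d)}$. Then $J(B_T,N)\ll1+(N/T^{2r})^{1/\kappa}$.
\end{lem}

\begin{proof}
Take $\rho_v=T^{-2}$ for real $v$ and $\rho_v=2/T$ for complex $v$. Then $Z\asymp N/T^{2r}$, so $Z\ll T^{1/(4d)}$. By Lemma \ref{lem:gallagher}, it suffices to show that each $\varrho=\varrho_{ijkl}$ is real at every complex place.

Put $D_v(i,j)=|\delta_{ij}|_v$ for finite $v$, and $D_v(i,j)=|\delta_{ij}|_v\,\rho_v^{-d_v}$ for $v\mid\infty$. These numbers are at most $1$, and their product over $v$ is $\asymp1/Z$ by \eqref{eq:delta}. As $|\varrho|_v\leqslant(D_v(i,k)D_v(j,l))^{-1}$, the absolute Weil height of $\varrho$ satisfies
\[
H(\varrho)^d=\prod_v\max(1,|\varrho|_v)\ll Z^2.
\]
Let $v$ be complex. Then $|\varrho_v|\ll Z$. For any two indices, $D_v(i,j)\gg1/Z$ gives $|X_{i,v}-X_{j,v}|\gg Z^{-1/2}T^{-1}$, while the real part of $X_{i,v}-X_{j,v}$ is $O(T^{-2})$. So this difference has argument $\pi/2+O(Z^{1/2}/T)$ modulo $\pi$. Consequently
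\[
|\varrho_v-\bar\varrho_v|\ll Z^{3/2}/T.
\]
The algebraic number $\varrho_v-\bar\varrho_v$ has degree at most $d(d-1)$ and height at most $2H(\varrho)^2$. If it were non-zero, Liouville's inequality \cite[\S1.5]{BG} would give $|\varrho_v-\bar\varrho_v|\gg Z^{-4(d-1)}$. Then $T\ll Z^{4d-5/2}$, which is false for large $T$.
\end{proof}

\section{Proof of the theorems}

\subsection{Proof of Theorem \ref{thm:disc}}

The box in Lemma \ref{lem:disc} has volume $\asymp1/\RN(R)$, and we may take $\rho_v=2/R_v$ for it. By Lemma \ref{lem:gallagher},
\[
J(B,N)\ll1+\frac{N}{\RN(R)\RN(\fq)}.
\]
The theorem now follows from Proposition \ref{prop:reduction}.

\subsection{Proof of Theorem \ref{thm:threshold}}

The upper bound follows from Lemma \ref{lem:segment}, Proposition \ref{prop:reduction}, Lemma \ref{lem:real} and \eqref{eq:dyadic}.

We first record two simple lower bounds. Lemma \ref{lem:short}, with $b$ supported on $(1)$, gives
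\begin{equation}\label{eq:triv1}
\CL(T,N)\gg T^{d+r-\eps},\qquad N\geqslant1.
\end{equation}
In particular $\SB(T)$ is not empty. For $\pi\in\SB(T)$ we have $\omega_\pi\ll T^\eps$; see \cite{HL} and \cite[Proposition 3.2]{Ma}. Moreover
\[
\sum_\fn|\lambda_\pi(\fn)|^2\,\RN(\fn)^{-s}=\zeta_F(s)L(s,\mathrm{Ad}\,\pi)/\zeta_F(2s).
\]
By the convexity bound, a smoothed sum of $|\lambda_\pi(\fn)|^2$ of length $N$ equals a positive constant times $N/\omega_\pi$, with error $O(N^{1/2+\eps}T^{d/2+\eps})$. Taking $a_\fn=\overline{\lambda_\pi(\fn)}$, we obtain
\begin{equation}\label{eq:triv2}
\CL(T,N)\gg N,\qquad N\geqslant T^{2d}.
\end{equation}
If $\kappa=1$, then $r=d$, and these two bounds complete the proof.

Assume now that $\kappa\geqslant2$, so that $r_2\geqslant1$. Let $\CN(M,\theta)$ be the number of $m\in\fd^{-1}$ in the sector \eqref{eq:sector}.

\begin{lem}\label{lem:dual}
Fix $\eta,\eta'>0$ and let $1\leqslant M\leqslant T^{1-\eta'}$. Then, for every $\theta$,
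\[
\CL\big(T,T^{2d+\eta}M^{-d}\big)\gg T^{2d-\eps}M^{-d}\,\CN(M,\theta).
\]
\end{lem}

\begin{proof}
Assume that $\CN(M,\theta)\geqslant1$. Take $V$ and $Y$ as in \S\ref{sec:sector}, and let $S_\pi$ be the common value of the two sides of \eqref{eq:voronoi}.

The support of $V$ lies in a box with $r$ sides $O(M)$ and $r_2$ sides $O(1)$. So the left side of \eqref{eq:voronoi} has $O(T^r)=O(T^{d-1})$ terms, each of norm $\asymp M^d$. As $V\geqslant0$, there is no cancellation between generators of the same ideal. Lemma \ref{lem:short} gives
\begin{equation}\label{eq:S-lower}
\sum_{\pi\in\SB(T)}\omega_\pi|S_\pi|^2\gg T^{d+r-\eps}M^{-d}\,\CN(M,\theta).
\end{equation}

By Lemma \ref{lem:hankel}, the right side of \eqref{eq:voronoi} equals $\sum_\fn a_\fn(t_\pi)\lambda_\pi(\fn)$ up to a negligible error, where
\[
a_\fn(t)=\frac1{\sqrt{\RN(\fn)}}\sum_{\substack{n\fd=\fn\\|n_v|\leqslant YT^\eps}}\widetilde V_t(n).
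\]
For small $\eps$, these coefficients are supported on $\RN(\fn)\leqslant Y^dT^\eta$. The inner sum has $O((\log T)^{r-1})$ terms by the unit theorem. So \eqref{eq:hankel} gives
\[
\sum_\fn\big|T^{|\alpha|}\partial^\alpha_ta_\fn(t)\big|^2\ll T^{-r_2+\eps}.
\]
We remove the dependence of the coefficients on $\pi$ by \eqref{eq:sobolev}:
\[
\bigg|\sum_\fn a_\fn(t_\pi)\lambda_\pi(\fn)\bigg|^2\ll\frac1{T^r}\sum_{\alpha\in\{0,1\}^r}\int_{[T,2T]^r}\bigg|\sum_\fn T^{|\alpha|}\partial_t^\alpha a_\fn(t)\,\lambda_\pi(\fn)\bigg|^2dt.
\]
Hence the left side of \eqref{eq:S-lower} is $\ll T^{-r_2+\eps}\CL(T,Y^dT^\eta)$. The lemma follows, since $d+r+r_2=2d$.
\end{proof}

\begin{lem}\label{lem:rich}
Let $1\leqslant Z\leqslant T^{1/(4d)}$ and $M^d=T^{2r_2}/Z$. If $C$ is large enough in terms of $F$, then there is $\theta$ with $\CN(M,\theta)\gg T^{r_2}Z^{1/\kappa-1}$.
\end{lem}

\begin{proof}
Fix $x^0\in F_\infty$ such that $x_v^0\neq0$ for real $v$, $\Im x^0_v=1$ for complex $v$, and $\Tr(bx^0)=0$ for all $b\in E$. The last condition says that $\sum d_v\Re x_v^0=0$, the sum being over the places above any given place of $E$. It can be met because above each place of $E$ there lies a complex place or at least two real places.

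Let $A=Z^{1/d}$. Let $L$ act on $F_\infty$ by $x_v\mapsto x_v/A$ for real $v$ and $x_v\mapsto(\Re x_v+iT\Im x_v)/A$ for complex $v$. It is self-adjoint for the trace form and has determinant $T^{r_2}/Z$. Fix a non-zero smooth $\Phi\geqslant0$, supported in a small neighborhood of $0$, with $\widehat\Phi\geqslant0$. Poisson summation gives
\begin{equation}\label{eq:poisson}
\sum_{m\in\fd^{-1}}\Phi(L^{-1}m-x^0)=c\,\frac{T^{r_2}}Z\sum_{b\in\CO}\widehat\Phi(Lb)\,\psi_\infty(-x^0Lb),\qquad c>0.
\end{equation}
For $b\in E$ we have $Lb=b/A$ and the character equals $1$. These $b$ contribute $\gg A^{[E:\BQ]}=Z^{1/\kappa}$ to the last sum.

Let $b\notin E$ and write $\|b\|=\max|b_v|$. For some complex $v$, the number $b_v-\bar b_v$ is a non-zero algebraic integer of degree at most $d(d-1)$, so $|\Im b_v|\gg\|b\|^{1-d(d-1)}$. Therefore
\[
\|Lb\|\gg A^{-1}\max\big(\|b\|,\,T\|b\|^{1-d(d-1)}\big)\geqslant A^{-1}T^{1/d^2}\geqslant T^{3/(4d^2)}.
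\]
By the rapid decay of $\widehat\Phi$, these $b$ contribute negligibly.

Thus the left side of \eqref{eq:poisson} has $\gg T^{r_2}Z^{1/\kappa-1}$ non-zero terms. The corresponding $m$ satisfy $|m_v|\asymp1/A$ for real $v$. For complex $v$ they satisfy $|m_v|\asymp T/A$ and $\arg m_v=\pi/2+O(1/T)$. By the unit theorem, multiplication by a single unit carries them all into a sector \eqref{eq:sector}.
\end{proof}

Fix a small $\eta>0$. If $N\leqslant T^{2r+2\eta}$, we use \eqref{eq:triv1}. Otherwise put $Z=N/T^{2r+\eta}$ and $M^d=T^{2r_2}/Z$. Then $1\leqslant M\leqslant T^{1-\eta/d}$ and $N=T^{2d+\eta}M^{-d}$. Lemmas \ref{lem:dual} and \ref{lem:rich} give
\[
\CL(T,N)\gg T^{2r-\eps}Z\cdot T^{r_2}Z^{1/\kappa-1}=T^{d+r-\eps}Z^{1/\kappa}.
\]
In both cases we have the required lower bound up to a factor $T^{O(\eta)}$, and $\eta$ is arbitrary.

\subsection{Proof of Theorem \ref{thm:global}}

For $\pi\in\SB(T)$, each $\Lambda_v(\pi)$ lies in $[0,5T^2]$. At each real place we use a single interval. At each complex place we cover this segment by $O(T^2/\rho)$ discs of radius $\rho$ centered on it, where $4T\leqslant\rho\leqslant5T^2$. Theorem \ref{thm:disc} gives
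\[
\CL^\flat(\SB(T),N)\ll(T^2/\rho)^{r_2}\big(T^{2r_1}\rho^{2r_2}+N\big).
\]
Take $\rho=4T$ if $N\leqslant T^{2r}$, take $\rho=5T^2$ if $N\geqslant T^{2d}$, and otherwise choose $\rho$ so that $T^{2r_1}\rho^{2r_2}\asymp N$. The bound becomes $T^{d+r}$, $N$ and $T^dN^{1/2}$ respectively. Now \eqref{eq:upper} follows from \eqref{eq:dyadic}.

For \eqref{eq:lower}, fix a small $\eta>0$. If $N\leqslant T^{2r+2\eta}$, then $N(T^{2d}/N)^{1/\kappa}\leqslant T^dN^{1/2}\leqslant T^{d+r+\eta}$, and we use \eqref{eq:triv1}. Otherwise put $M^d=T^{2d+\eta}/N$. Since $2r\geqslant d$, we have $T^{\eta/d}\leqslant M\leqslant T^{1-\eta/d}$. The integers of $E$ whose conjugates all lie in $[M,2M]$ belong to the sector \eqref{eq:sector} with $\theta=0$. Hence $\CN(M,0)\gg M^{d/\kappa}$, and Lemma \ref{lem:dual} gives \eqref{eq:lower}, as $\eta$ is arbitrary.

Finally, $T^dN^{1/2}\leqslant\max(T^{d+r},N)$ unless $T^{2r}<N<T^{2d}$. This range is empty if $\kappa=1$. If $\kappa=2$, then \eqref{eq:lower} reads $\CL(T,N)\gg T^{d-\eps}N^{1/2}$ there. So \eqref{eq:exact} follows from \eqref{eq:upper}, \eqref{eq:lower}, \eqref{eq:triv1} and \eqref{eq:triv2}.

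\subsection{Proof of Corollary \ref{cor:main}}

If $\nu\leqslant2r$ or $\nu\geqslant2d$, the inequality follows from \eqref{eq:upper}. Otherwise $r<d$, so $\kappa\geqslant2$. For $2r<\nu\leqslant d+r$, Theorem \ref{thm:threshold} and monotonicity in $N$ show that $\CL(T,N)$ exceeds $T^{d+r}$ by a power of $T$. For $d+r\leqslant\nu<2d$, \eqref{eq:lower} shows that it exceeds $N$ by a power of $T$.

\end{document}
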